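\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\PP{\mathbb{P}}
\def\A{\mathcal{A}}
\def\K{\mathcal{K}}
\def\OO{\mathcal{O}}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title[Filter banks without lifting factorizations]{Two-channel filter banks in the plane without lifting factorizations.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask whether all compactly supported bi-orthogonal generators of a shift-invariant space can be obtained from each other by lifting steps. Theorems of Suslin and of Bachmuth and Mochizuki leave one case open, that of two generators in the plane. This is the question whether $SL_2(k[s^{\pm1},t^{\pm1}])$ is generated by elementary matrices. We show that the answer is no for every field $k$ other than the prime fields $\F_p$, by constructing a homomorphism from this group onto $k/\Z$ that vanishes on all elementary matrices. It follows that every dilation of the plane with determinant $\pm2$ has compactly supported bi-orthogonal scaling functions whose filter bank has no lifting factorization. The homomorphism comes from a first order noncommutative deformation of the torus.
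\end{abstract}

\maketitle

\section{Introduction.}
A basis of translates is most useful when it can be built, and applied, in small steps. Let $\K\subset L^2(\R^n)$ be a closed shift-invariant subspace and let $\A$ be the group algebra of $\Z^n$, i.e.\ the Laurent polynomials in $n$ variables. R\o ysland \cite{Roy} deduced from Swan's theorem \cite{Swan} that if $\K$ has compactly supported dual frame generators, then it has compactly supported bi-orthogonal generators $\phi_1,\dots,\phi_r$ and $\tilde\phi_1,\dots,\tilde\phi_r$. All other such generators are obtained from these by matrices in $GL_r(\A)$, and one would like to know how to produce them. The standard method is lifting \cite{Swe}. A \textit{lifting step} replaces $\phi_i$ by $\phi_i+a\phi_j$ and $\tilde\phi_j$ by $\tilde\phi_j-a^*\tilde\phi_i$, where $a\in\A$ and $i\neq j$. Asking whether lifting steps, translations and rescalings give everything is the same as asking whether $SL_r(\A)$ is generated by elementary matrices. Applied to polyphase matrices, the question is whether every finite perfect reconstruction filter bank with $r$ channels has a lifting factorization.

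For $n=1$ the answer is yes by the Euclidean algorithm, see Daubechies and Sweldens \cite{DS}. For $r\geq3$ it is yes by a theorem of Suslin \cite{Sus}. For $r=2$ and $n\geq3$ it is no by a theorem of Bachmuth and Mochizuki \cite{BM}. They left open the case $r=n=2$, and as far as we know it has remained open, see \cite{Abr} for the algebraic side and \cite{THK} for filter banks. It is the case of the quincunx filter banks that are used for images. For the polynomial ring in two variables there is Cohn's counterexample \cite{Cohn}, see also \cite{GMV} and \cite{Park}. That example becomes elementary once the variables are invertible, and the degree arguments behind it are lost.

In this paper we settle the remaining case. Let $k$ be a field and consider the matrices
\begin{equation}\label{M}
M_\lambda=\begin{pmatrix}1-\lambda(s-1)(t-1)&\lambda(s-1)^2\\-\lambda(t-1)^2&1+\lambda(s-1)(t-1)\end{pmatrix},\qquad\lambda\in k.
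\end{equation}
In Theorem \ref{main} we prove that \textit{$M_\lambda$ is a product of elementary matrices over $k[s^{\pm1},t^{\pm1}]$ if and only if $\lambda$ is an integer.} The reason is a homomorphism
$$
\Phi:SL_2(k[s^{\pm1},t^{\pm1}])\longrightarrow k/\Z
$$
which vanishes on elementary matrices and satisfies $\Phi(M_\lambda)=\lambda$. Here and below, $\Z$ also denotes its image in $k$. The consequences for shift-invariant spaces and wavelets are Theorems \ref{spaces} and \ref{wavelets}. Our method says nothing about the rings $\F_p[s^{\pm1},t^{\pm1}]$ and $\Z[t^{\pm1}]$, and we do not determine the kernel of $\Phi$.

The idea is to deform the Laurent polynomials to first order in the direction of the quantum torus. A $2\times2$ matrix has an almost canonical deformation, and so does every extension of $\A^2$ to a vector bundle on $\PP^1\times\PP^1$. The deformation is trivial along the boundary of the torus. This lets us compare the determinants of cohomology of all these extensions, and $\Phi$ measures how a matrix acts on them. The central extension in Section 2 is a variant of that of Steinberg and Matsumoto \cite{Mat}, and the determinants are those of Knudsen and Mumford \cite{KM}. Noncommutative deformations of bundles on surfaces have been studied for other purposes, for instance in \cite{KKO}.

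\section{Matrices, brackets and deformations.}

\subsection{Elementary matrices.}
For a commutative ring $B$, let $E_r(B)$ be the group generated by the elementary matrices, and let $GE_r(B)$ be generated by $E_r(B)$ and the invertible diagonal matrices. The group $GE_2(B)$ is generated by
$$
e(\mu)=\begin{pmatrix}1&\mu\\0&1\end{pmatrix},\quad d(u)=\begin{pmatrix}u&0\\0&1\end{pmatrix},\quad w=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad\mu\in B,\ u\in B^*.
$$
We put $d'(u)=wd(u)w$. Recall that $GE_2(B)\cap SL_2(B)=E_2(B)$, and that $GE_2(B)=GL_2(B)$ if $B$ is local or Euclidean. For a column $v=(f_1,f_2)^T$ we put
$$
T_v(\mu)=I+\mu\,v\,(-f_2,f_1).
$$
This equals $he(\mu)h^{-1}$ whenever $h$ has determinant $1$ and first column $v$.

\subsection{The bracket.}
Until Theorem \ref{main}, we assume that $k$ is algebraically closed. Let $\A=k[s^{\pm1},t^{\pm1}]$, $F=k(s,t)$, and $X=\operatorname{Spec}\A\subset Y=\PP^1\times\PP^1$. The complement of $X$ consists of four \textit{boundary lines}, which meet in four \textit{corners}. All other irreducible curves in $Y$ are called \textit{interior}. We write $\OO_x$ and $\OO_C$ for the local rings of $Y$ at a closed point $x$ and at the generic point of a curve $C$.

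For $a,b\in F$ and $u,u'\in F^*$, we define
$$
\{a,b\}=st(\partial_sa\,\partial_tb-\partial_ta\,\partial_sb),\qquad\delta_u(a)=\frac{\{u,a\}}{u},\qquad[u,u']=\frac{\{u,u'\}}{uu'}.
$$
The bracket comes from a regular bivector field on $Y$ that vanishes on the boundary lines. Inverting or interchanging the variables only changes its sign, so in arguments about a boundary line $D$ we will take $D=\{t=0\}$. We have $\delta_{uu'}=\delta_u+\delta_{u'}$, and $[\cdot,\cdot]$ is bi-additive on $F^*\times F^*$. Let $\Lambda\subset F$ be the additive group generated by all $[u,u']$.

A function on a line with coordinate $s$ is \textit{logarithmic} if it equals $sf'/f$ for some $f\in k(s)^*$. These are the finite sums $n_0+\sum_{p\neq0}n_p\,s/(s-p)$ with integer coefficients. So a logarithmic function is regular with integer values at $0$ and $\infty$, and it is an integer constant if it has no poles.

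\begin{lemma}\label{log}
Let $\eta\in\Lambda$.
\begin{enumerate}
\item If $D$ is a boundary line, then $\eta\in\OO_D$ and $\eta|_D$ is logarithmic. Every logarithmic function on $D$ arises in this way.
\item If $p\in k^*$, then $(s-p)\eta/s$ is regular at the generic point of the line $s=p$, and its restriction to this line is a logarithmic function of $t$.
\item If $\eta\in\A$, then $\eta\in\Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $a,b\in\OO_D^*$. Then $[t^ma,t^nb]=n\,s\partial_sa/a-m\,s\partial_sb/b+[a,b]$, and the last term vanishes on $D$. This gives (1). We get (2) in the same way from $[s-p,b]=\frac{s}{s-p}\,t\partial_tb/b$. If $\eta\in\A$, then $\eta$ has no poles on $Y$ by (1). It is therefore constant, and it is an integer by (1) again.
\end{proof}

\subsection{Deformed matrices.}
Let $\hbar$ be a variable with $\hbar^2=0$, and write $V[\hbar]=V\oplus\hbar V$ for a vector space or a sheaf $V$. The product $a*b=ab+\hbar\{a,b\}$ on $F[\hbar]$ is associative. For $\mu\in F$ and $u\in F^*$, we define $k[\hbar]$-linear automorphisms of $F^2[\hbar]$ by
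$$
\hat e(\mu)z=(z_1+\mu*z_2,\,z_2),\qquad\hat d(u)z=(uz_1,\,z_2-\hbar\delta_uz_2),\qquad\hat wz=(z_2,z_1),
$$
and we put $\hat d'(u)=\hat w\hat d(u)\hat w$. Suppose $B\subset F$ is a $k$-subalgebra that is closed under the bracket. We let $\hat G(B)$ be the group generated by these maps with $\mu\in B$ and $u\in B^*$. It preserves $B^2[\hbar]$, and reduction modulo $\hbar$ maps it onto $GE_2(B)$. A \textit{lift} of $g\in GL_2(F)$ is an element $\hat g\in\hat G(F)$ that reduces to $g$.

\begin{lemma}\label{central}
The kernel of $\hat G(F)\to GL_2(F)$ is central, and it consists of the multiplications by $1+\hbar\eta$ with $\eta\in\Lambda$.
\end{lemma}
\begin{proof}
These multiplications commute with the generators. The Leibniz rule gives
\begin{gather}
\hat e(\mu)\hat e(\mu')=\hat e(\mu+\mu'),\qquad\hat d(u)\hat d(u')=\hat d(uu'),\label{rel1}\\
\hat d(u)\hat e(\mu)=\hat e(u\mu)\hat d(u),\qquad\hat d'(u)\hat e(\mu)=\hat e(\mu/u)\hat d'(u),\label{rel2}\\
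\hat d(u)\hat d'(u')=(1+\hbar[u',u])\,\hat d'(u')\hat d(u).\label{rel3}
\end{gather}
Hence the products $\hat e(\mu)\hat d(u)\hat d'(u')(1+\hbar\eta)$ with $\eta\in\Lambda$ form a subgroup $H$ of $\hat G(F)$. Generators with constant entries are undeformed, so $\hat w\hat e(1)\hat w=\hat e(1)\hat d(-1)\hat w\hat e(1)$. Conjugating by $\hat d'(\mu)$, we get $\hat w\hat e(\mu)\hat w\in H\hat wH$ for $\mu\neq0$. It follows that $H\cup H\hat wH$ is a group, so it equals $\hat G(F)$. Elements of $H\hat wH$ do not reduce to upper triangular matrices, so the kernel lies in $H$. The claim follows.
\end{proof}

By \eqref{rel1} and \eqref{rel2}, the lift $\hat h\hat e(\mu)\hat h^{-1}$ of a transvection $T=he(\mu)h^{-1}$ depends only on $T$. We call it the \textit{canonical lift} $\hat T$. Canonical lifts are preserved by conjugation in $\hat G(F)$, and $(\hat T-1)^2=0$.

\begin{lemma}\label{local}
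Let $T=T_v(\mu)$, where $v=(f_1,f_2)^T$. For $\varphi\in F$ we have
$$
(\hat T-1)(f_1*\varphi,\,f_2*\varphi)=\hbar\,\mu\{f_1,f_2\}\varphi\,v.
$$
\end{lemma}
\begin{proof}
Both sides vanish if $f_1=0$. Otherwise we take $\hat h=\hat w\hat e(f_2/f_1)\hat w\,\hat d(f_1)\hat d'(f_1^{-1})$, which reduces to a matrix of determinant $1$ with first column $v$. We have
$$
\hat d(f_1)\hat d'(f_1^{-1})z=(f_1*z_1,\,f_1^{-1}*z_2),\qquad f_2-(f_2/f_1)*f_1=\hbar\{f_1,f_2\}/f_1.
$$
So $\hat h^{-1}(f_1*\varphi,f_2*\varphi)=(\varphi,\hbar\{f_1,f_2\}\varphi)$. It remains to apply $\hat e(\mu)-1$ and then $\hat h$.
\end{proof}

\subsection{Determinants.}
By a \textit{deformation} of a coherent sheaf $N$ on $Y$ we mean a sheaf $\hat N$ of $k[\hbar]$-modules with $\hat N/\hbar\hat N=N$, such that multiplication by $\hbar$ induces an isomorphism $N\to\hbar\hat N$. We do not require any module structure over $\OO_Y$. If a map of deformations reduces to an injective map of coherent sheaves, then it is injective and its cokernel is a deformation. A \textit{trivialization} is an isomorphism $\theta:N[\hbar]\to\hat N$ that reduces to the identity.

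The \v Cech complex of $\hat N$ for a fixed finite affine cover is a bounded complex of free $k[\hbar]$-modules, and it reduces to the \v Cech complex of $N$. It is therefore perfect and has a determinant $\det R\Gamma(\hat N)$, see \cite{KM}. Let $\Theta(\hat N)$ be the set of isomorphisms
$$
\det R\Gamma(N)\otimes k[\hbar]\longrightarrow\det R\Gamma(\hat N)
$$
that reduce to the identity, taken modulo $1+\hbar\Z$. The group $k/\Z$ acts simply transitively on this set, with $c$ acting as $1+\hbar c$. We will use the following standard properties of determinants.
\begin{enumerate}
\item[(D1)] An exact sequence $0\to\hat N'\to\hat N\to\hat N''\to0$ gives an addition $\Theta(\hat N')\times\Theta(\hat N'')\to\Theta(\hat N)$. It is associative for filtrations and commutative for direct sums.
\item[(D2)] A trivialization $\theta$ gives a point $[\theta]\in\Theta(\hat N)$, compatibly with (D1). If $\alpha$ is a $k$-linear endomorphism of the sheaf $N$, then $[\theta(1+\hbar\alpha)]-[\theta]$ is the alternating trace of $\alpha$ on $H^*(Y,N)$.
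\item[(D3)] An isomorphism $\hat\gamma:\hat N\to\hat N'$ with reduction $\gamma$ gives a bijection $\Theta(\hat N)\to\Theta(\hat N')$, by composing with $\det\hat\gamma$ and $(\det\gamma)^{-1}$. It is compatible with (D1) and (D2).
\end{enumerate}

\section{The bundles that extend $\A^2$.}

\subsection{Extensions.}
An \textit{extension} is a choice of an $\OO_D$-lattice $L_D\subset F^2$ for each boundary line $D$. We put $L_C=\OO_C^2$ for interior curves $C$. The sheaf $E$ whose sections on $U$ are the vectors that lie in $L_C$ for all curves $C$ meeting $U$ is reflexive, so it is a vector bundle on $Y$. We identify the extension with $E$.

For each curve $C$ we write $L_C=g\OO_C^2$ and put $\hat L_C=\hat g\,\OO_C^2[\hbar]$. Here $\hat g$ is any lift of $g$ if $C$ is a boundary line, and $\hat g=1$ if $C$ is interior. This does not depend on the choices, since $\hat G(\OO_D)$ maps onto $GL_2(\OO_D)$ and $\Lambda\subset\OO_D$. Let $\hat E$ be the sheaf defined by the $\hat L_C$ in the same way as $E$.

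Let $B_x$ be the ring obtained from $\OO_x$ by inverting the equations of the boundary lines through $x$.

\begin{lemma}\label{ge}
We have $GE_2(B_x)=GL_2(B_x)$ for every $x\in Y$.
\end{lemma}
\begin{proof}
For $x\in X$ the ring is local. Otherwise, let $\tau$ be the equation of a boundary line through $x$. It is enough to transform each unimodular pair $(a,b)$ over $B_x$ into a pair with an invertible entry, so we may assume that $ab\neq0$. After multiplying by units of $B_x$, we may assume that $a$ and $b$ lie in $\OO_x$ and are not divisible by any boundary equation. They are then coprime, and we use induction on the length of $\OO_x/(a,b)$. If it is zero, one entry is a unit. If not, we use that $\OO_x/\tau$ is a discrete valuation ring to write, say, $a-cb=\tau a'$. The length of $\OO_x/(a',b)$ is smaller by the length of $\OO_x/(\tau,b)$, which is positive, and removing further boundary factors does not increase it.
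\end{proof}

We will say that $\hat g$ is \textit{adapted to $E$ at $x$} if $\hat g\in\hat G(B_x)$ and $E_x=g\OO_x^2$. Such a $\hat g$ exists by Lemma \ref{ge}, and it is then adapted at all points near $x$.

\begin{proposition}\label{flat}
The sheaf $\hat E$ is a deformation of $E$. If $E'\subset E$, then $\hat E'\subset\hat E$.
\end{proposition}
\begin{proof}
If $\hat g$ is adapted at $x$, then $\hat L_C=\hat g\,\OO_C^2[\hbar]$ for every curve $C$ through $x$. So $\hat E_x=\hat g\,\OO_x^2[\hbar]$, which proves the first claim. Since $\delta_t=-s\partial_s$ preserves each $t^m\OO_D$, we have
\begin{equation}\label{diag}
\hat d(t^m)\hat d'(t^n)\,\OO_D^2[\hbar]=(t^m\OO_D\oplus t^n\OO_D)[\hbar].
\end{equation}
The second claim now follows from the elementary divisor theorem.
\end{proof}

\subsection{Trivializations along the boundary.}
Let $D$ be a boundary line. We write $\hat E|_D$ for the quotient of $\hat E$ by the deformation of the extension $E(-D)$. It is a deformation of $E|_D$. If $L_D=g\OO_D^2$, then by \eqref{diag} the map $gz\mapsto\hat gz$ induces a trivialization $\theta_{\hat g}$ of $\hat E|_D$ at the generic point of $D$. We call the maps $\theta_{\hat g}$ \textit{admissible}.

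\begin{lemma}\label{triv}
If $\theta$ is admissible, then the admissible maps are exactly the maps $\theta(1+\hbar\rho)$, where $\rho$ is a logarithmic function on $D$. Some admissible map is a trivialization of $\hat E|_D$ on all of $D$, and it is unique up to $1+\hbar\Z$.
\end{lemma}
\begin{proof}
Two choices of $\hat g$ differ by an element of $\hat G(\OO_D)$ and a factor $1+\hbar\eta$ with $\eta\in\Lambda$. Since $\{\OO_D,\OO_D\}\subset t\OO_D$, the generators of $\hat G(\OO_D)$ act modulo $t$ as the undeformed matrices. So the first claim follows from Lemma \ref{log}(1).

If $\hat g$ is adapted at $x\in D$, then $\theta_{\hat g}$ is a trivialization near $x$. Fix an admissible $\theta$ and write $\theta=\theta_{\hat g}(1+\hbar\rho_x)$. Then $\theta$ is a trivialization near $x$ if and only if $\rho_x$ is regular at $x$. This holds at the corners and at all but finitely many other points. At each remaining point $s=p$, there is an integer $n_p$ such that $\rho_x-n_ps/(s-p)$ is regular. Multiplying $\theta$ by $1-\hbar\sum n_ps/(s-p)$ gives a trivialization on all of $D$. Two such trivializations differ by a logarithmic function without poles, which is an integer.
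\end{proof}

We call these global trivializations \textit{distinguished}. An inclusion $E'\subset E$ of extensions is \textit{simple} if the lattices differ at one line $D$ only, and there $L_D/L_D'$ has length one. In this case $N=E/E'$ and $\ell=E'/E(-D)$ are line bundles on $D$. We may choose $g$ such that $L_D=g\OO_D^2$ and $L'_D=gd'(t)\OO_D^2$. By \eqref{diag}, every admissible map carries $\ell[\hbar]$ to the image $\hat\ell$ of $\hat E'$ at the generic point. So a distinguished trivialization induces trivializations of $\hat\ell$ and of $\hat N=\hat E/\hat E'$. The resulting point of $\Theta(\hat N)$ is independent of all choices, by (D2). Adding it, we get a $k/\Z$-equivariant bijection
\begin{equation}\label{step}
\Theta(\hat E')\longrightarrow\Theta(\hat E).
\end{equation}

\subsection{Comparison of all extensions.}

\begin{proposition}\label{compare}
Let $E'\subset E$ be extensions. The composite of the maps \eqref{step} along a chain of simple inclusions from $E'$ to $E$ does not depend on the chain.
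\end{proposition}
\begin{proof}
As in the proof of the Jordan--H\"older theorem, it is enough to consider two different simple inclusions $E_1,E_2\subset E$ and to compare the two chains from $E_{12}=E_1\cap E_2$ to $E$.

Suppose first that both inclusions belong to the same line $D$, so that $E_{12}=E(-D)$. Let $\theta$ be a distinguished trivialization of $\hat E|_D$. We will show that the chain through $E_1$ amounts to adding $[\theta]$. By symmetry, the same is then true for $E_2$.

The step $E_1\subset E$ uses the trivialization that $\theta$ induces on the deformation of $E/E_1$. The step $E(-D)\subset E_1$ uses a trivialization of $\hat\ell$, where $\ell=E_1/E(-D)$, that comes from $\hat E_1|_D$. We must compare it with the restriction of $\theta$ to $\hat\ell$. Choose $g$ as above, so that $\hat g\hat d'(t)$ defines an admissible map for $E_1$. We have
$$
\hat d'(t)(z_1,0)=(z_1+\hbar\,s\partial_sz_1,\,0).
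$$
By Lemma \ref{triv}, the two trivializations of $\hat\ell$ therefore differ by $1+\hbar\alpha$, where $\alpha=s\partial_s+\rho$ in terms of a rational section of $\ell$, and $\rho$ is logarithmic. A change of the rational section adds a logarithmic function to $\rho$, so we may use a generator of $\ell$ over $D\setminus\{\infty\}$. Both trivializations are defined on all of $D$, so $\alpha$ is an endomorphism of the sheaf $\ell$. Hence $\rho$ has no poles, and it is an integer. The monomial bases of $H^0(\ell)$ and $H^1(\ell)$ then consist of eigenvectors of $\alpha$ with integer eigenvalues. By (D2), the two trivializations give the same point of $\Theta(\hat\ell)$, and the claim follows from (D1).

Suppose next that $E_1$ and $E_2$ belong to different lines $D_1$ and $D_2$. We put
$$
N_i=E/E_i,\qquad N_1'=E_2/E_{12}\subset N_1,\qquad N_2'=E_1/E_{12}\subset N_2.
$$
Then $Q=E/(E_1+E_2)$ equals both $N_1/N_1'$ and $N_2/N_2'$, and the same holds for the deformations. The bundles $E$ and $E_2$ have the same lattice at $D_1$, and they agree on $D_1$ away from the corners. So their distinguished trivializations along $D_1$ differ by a logarithmic function without poles, and we may take them equal at the generic point. The trivialization of $\hat N_1$ then restricts to that of $\hat N_1'$, and it induces a trivialization $\kappa_1$ of $\hat Q$. In the same way $D_2$ gives a trivialization $\kappa_2$ of $\hat Q$. By (D1), the two chains differ by $[\kappa_1]-[\kappa_2]$.

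The sheaf $Q$ is zero unless $D_1$ and $D_2$ meet in a corner $x$, and then it is annihilated by the maximal ideal of $x$. Choose $\hat g$ adapted to $E$ at $x$. The trivialization $gz\mapsto\hat gz$ of $\hat E_x$ induces admissible maps along both lines. So $\kappa_1$ and $\kappa_2$ each differ from one and the same trivialization of $\hat Q$ by the value at $x$ of a logarithmic function. These values are integers, so $[\kappa_1]=[\kappa_2]$.
\end{proof}

The intersection of two extensions is an extension. Proposition \ref{compare} therefore identifies all the sets $\Theta(\hat E)$ with one set $\Theta$, on which $k/\Z$ acts simply transitively.

\section{A character of $GL_2(\A)$.}
We will say that a lift $\hat\gamma$ of $\gamma\in GL_2(\A)$ is \textit{regular} if it preserves $\OO_C^2[\hbar]$ for every interior curve $C$. The regular lifts form a group.

\begin{lemma}\label{regular}
Every $\gamma\in GL_2(\A)$ has a regular lift, and it is unique up to $1+\hbar\Z$.
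\end{lemma}
\begin{proof}
Uniqueness follows from Lemma \ref{central} and Lemma \ref{log}(3). Since $k(s)[t^{\pm1}]$ is Euclidean, $\gamma$ has a lift $\hat\gamma\in\hat G(k(s)[t^{\pm1}])$. It preserves $\OO_C^2[\hbar]$ for all interior curves except finitely many lines $C_p=\{s=p\}$.

For each $x\in C_p\cap X$, choose a lift $\hat\gamma_x\in\hat G(\OO_x)$ and write $\hat\gamma=\hat\gamma_x(1+\hbar\eta_x)$. For a curve $C$ through $x$, the lift $\hat\gamma$ preserves $\OO_C^2[\hbar]$ if and only if $\eta_x\in\OO_C$. So $C_p$ is the only possible pole of $\eta_x$ through $x$. By Lemma \ref{log}(2), $(s-p)\eta_x/s$ lies in $\OO_x$ and restricts to a logarithmic function on $C_p$. This function does not depend on $x$, since $\eta_x-\eta_{x'}\in\OO_{C_p}$. Hence it has no poles and is an integer $n_p$. We have $[s-p,t]=s/(s-p)$, so multiplying $\hat\gamma$ by $1-\hbar\sum n_p[s-p,t]$ gives a regular lift.
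\end{proof}

A regular lift $\hat\gamma$ maps $\hat E$ isomorphically onto the deformation of the extension $\gamma E$. Since $\hat\gamma\,\theta_{\hat g}=\theta_{\hat\gamma\hat g}\,\gamma$, it carries distinguished trivializations to distinguished trivializations. By (D3), the group of regular lifts acts on $\Theta$, and the action commutes with $k/\Z$. So each $\hat\gamma$ acts as translation by an element of $k/\Z$. For $n\in\Z$, the lift $1+\hbar n$ acts on $\Theta(\hat E)$ as translation by $n\chi(E)$, which is zero in $k/\Z$. By Lemma \ref{regular}, we have obtained a homomorphism
$$
\Phi:GL_2(\A)\longrightarrow k/\Z.
$$
If $\gamma E=E$, then $\Phi(\gamma)$ is given by
\begin{equation}\label{fixed}
\det(\hat\gamma\,|\,R\Gamma(\hat E))=(1+\hbar\,\Phi(\gamma))\det(\gamma\,|\,R\Gamma(E)).
\end{equation}

\begin{theorem}\label{trace}
Let $f_1,f_2\in\A$ be coprime, let $v=(f_1,f_2)^T$ and let $\mu\in\A$. Then $\Phi(T_v(\mu))$ is the trace of multiplication by $\mu\{f_1,f_2\}$ on the finite dimensional space $\A/(f_1,f_2)$. In particular, $\Phi$ vanishes on $E_2(\A)$.
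\end{theorem}
\begin{proof}
We may assume that $\mu\neq0$. Put $T=T_v(\mu)=he(\mu)h^{-1}$, $\xi=T-1$ and $\hat\xi=\hat T-1$. For each interior curve $C$ we can choose $h\in SL_2(\OO_C)$, so the canonical lift $\hat T$ is regular. Taking $L_D=h\,d(t^{-n})\OO_D^2$ with $n$ large, and similarly at the other boundary lines, we get an extension $E$ with $TE=E$. Let $K\subset E$ be the kernel of $\xi$, so that $\xi E\subset K$. After twisting $E$ by an ample divisor supported on the boundary, we may assume that $K$ and $\xi E$, and hence $E$, have no higher cohomology.

Let $V=H^0(E)$ and $V_1=H^0(K)$, and choose a complement $V_2$ of $V_1$. The $k[\hbar]$-module $H^0(\hat E)$ is free with reduction $V$. If we identify it with $V[\hbar]$, then
$$
\hat\xi=\begin{pmatrix}\hbar a&\xi+\hbar b\\\hbar c&\hbar a'\end{pmatrix},
$$
where $\xi:V_2\to V_1$ is injective. The equation $\hat\xi^2=0$ gives $\xi c=0$ and $a\xi+\xi a'=0$. So $c=0$, and $a$ preserves $\xi V$ and has trace $-\Tr a'$ there. By \eqref{fixed},
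$$
\Phi(T)=\Tr a+\Tr a'=\Tr(a\,|\,V_1/\xi V),\qquad V_1/\xi V=H^0(K/\xi E).
$$

The map $a$ on this quotient has a local description. If $z$ is a local section of $K$ and $\hat z\in\hat E$ reduces to $z$, then $\hat\xi\hat z=\hbar\,a(z)$, and $a(z)$ is well defined modulo $\xi E$. Let $\hat g$ be adapted to $E$ at $x\in Y$, with $\hat g=1$ if $x\in X$. Then $\hat g^{-1}\hat T\hat g$ is the canonical lift of a transvection $T_{v'}(\mu')$, where $\mu'\in\OO_x$ and $v'$ has coprime entries $f_1',f_2'\in\OO_x$. Put $J=(f_1',f_2')$. In this frame we have $K_x=\OO_xv'$ and $(\xi E)_x=\mu'Jv'$. By Lemma \ref{local}, $a$ is multiplication by $\mu'\{f_1',f_2'\}$.

The image of $a$ therefore lies in the subsheaf of finite length with stalks $\mu'\OO_xv'/\mu'Jv'\cong\OO_x/J$, and we may compute the trace there. At a boundary point the bracket vanishes, so $a$ is nilpotent on the stalk. The points of $X$ contribute the trace in the statement. Elementary matrices correspond to $v=(1,0)^T$ and $v=(0,1)^T$, where $\A/(f_1,f_2)=0$.
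\end{proof}

\begin{theorem}\label{main}
Let $k$ be any field and let $\A=k[s^{\pm1},t^{\pm1}]$. There is a surjective homomorphism $SL_2(\A)\to k/\Z$ that vanishes on $E_2(\A)$ and maps the matrix $M_\lambda$ in \eqref{M} to $\lambda$. We have $M_\lambda\in GE_2(\A)$ if and only if $\lambda\in\Z$. In particular, $SL_2(\A)\neq E_2(\A)$ unless $k$ is one of the fields $\F_p$.
\end{theorem}
\begin{proof}
We construct $\Phi$ over an algebraic closure $\bar k$ and compose it with a $k$-linear projection $\bar k\to k$. We have $M_\lambda=T_v(\lambda)$ with $v=(s-1,t-1)^T$, and $\{s-1,t-1\}=st$ has the value $1$ at $s=t=1$. So $\Phi(M_\lambda)=\lambda$ by Theorem \ref{trace}. Since $GE_2(\A)\cap SL_2(\A)=E_2(\A)$, it follows that $M_\lambda\notin GE_2(\A)$ for $\lambda\notin\Z$.

For the converse, consider the matrices
$$
\gamma_1=\begin{pmatrix}1&0\\1-s^{-1}\!\cdot(s-t+1)&s^{-1}\end{pmatrix}=\begin{pmatrix}1&0\\(t-1)/s&1/s\end{pmatrix},\qquad
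\gamma_2=\begin{pmatrix}1/t&(s-1)/t\\0&1\end{pmatrix}
$$
in $GE_2(\A)$. A direct computation gives $\gamma_1\gamma_2\gamma_1^{-1}\gamma_2^{-1}=M_1$, and $M_n=M_1^n$.
\end{proof}

\begin{corollary}
If $k$ is infinite, then $SL_2(k[s^{\pm1},t^{\pm1}])$ is not generated, even as a normal subgroup, by the elementary matrices and finitely many other matrices. For every field $k$, we have $SL_2(k[s,t^{\pm1}])\neq E_2(k[s,t^{\pm1}])$.
\end{corollary}
\begin{proof}
If $k$ is infinite, then $k/\Z$ is not finitely generated. For the second claim, choose $\lambda\in\bar k$ with $\lambda\notin\Z$, and let $v=(s,t-1)^T$. The substitution $s\mapsto\lambda(s-1)$ maps $k[s,t^{\pm1}]$ into $\bar k[s^{\pm1},t^{\pm1}]$. By Theorem \ref{trace}, it takes $T_v(1)$ to a matrix on which $\Phi$ has the value $\lambda$.
\end{proof}

\begin{remark}
The size $2$ enters in Lemma \ref{central}. The relations among $2\times2$ elementary matrices only involve products $u\mu u$, and $u*\mu*u=u^2\mu$. For larger matrices, commutators produce the deformed product $\mu*\mu'$ itself. This agrees with Suslin's theorem.
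\end{remark}

\section{Two applications to wavelet theory.}
From now on, $\A$ is the group algebra of $\Z^n$ over $\C$. It acts on $L^2(\R^n)$ by translations.

\subsection{Generators of shift-invariant subspaces.}
Suppose that $\K\subset L^2(\R^n)$ is a closed shift-invariant subspace with compactly supported bi-orthogonal generators $\phi=(\phi_1,\dots,\phi_r)^T$ and $\tilde\phi=(\tilde\phi_1,\dots,\tilde\phi_r)^T$ in $\K$. They are dual bases of the $\A$-module of compactly supported elements in $\K$, see \cite[Corollary 3.5]{Roy}. So the systems of such generators are exactly the pairs $P\phi$, $(P^*)^{-1}\tilde\phi$ with $P\in GL_r(\A)$. We will say that two systems are \textit{equivalent} if they are connected by lifting steps and by translations and rescalings of single generators. The equivalence classes correspond to the cosets of $GE_r(\A)$ in $GL_r(\A)$.

\begin{theorem}\label{spaces}
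If $n=1$ or $r\neq2$, then all systems of compactly supported bi-orthogonal generators for $\K$ are equivalent. If $n\geq2$ and $r=2$, then there are uncountably many equivalence classes.
\end{theorem}
\begin{proof}
The case $r=1$ is clear, and $\A$ is Euclidean if $n=1$. For $r\geq3$, Suslin \cite{Sus} proved that $SL_r(\A)=E_r(\A)$. Let $r=2$ and $n\geq2$, and form $M_\lambda$ with the first two variables. If $M_\lambda M_{\lambda'}^{-1}=M_{\lambda-\lambda'}$ lies in $GE_2(\A)$, then we set the other variables equal to $1$ and get $\lambda-\lambda'\in\Z$ from Theorem \ref{main}.
\end{proof}

\subsection{Bi-orthogonal scaling functions.}
Let $A$ be an integer $2\times2$ matrix with $|\det A|=2$ and both eigenvalues outside the closed unit disc, and let $g_1\in\Z^2\setminus A\Z^2$. A finitely supported mask $(m_g)_{g\in\Z^2}$ defines the operator
$$
Sf(x)=\sum_gm_gf(Ax-g)
$$
and the \textit{polyphase row} $(\sum_gm_{Ag}z^g,\ \sum_gm_{Ag+g_1}z^g)\in\A^2$, where $z=(s,t)$. A function $\phi$ is \textit{refinable} with this mask if $S\phi=\phi$. A choice of compactly supported wavelet with a compactly supported dual, as in \cite{CDF}, completes the row to a polyphase matrix in $GL_2(\A)$. A \textit{lifting factorization} expresses this matrix as an element of $GE_2(\A)$. Whether one exists does not depend on $g_1$.

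\begin{theorem}\label{wavelets}
For every such $A$ there are real, compactly supported and refinable functions $\phi,\tilde\phi\in L^2(\R^2)$, with integral $1$ and bi-orthogonal translates, such that no polyphase matrix for $\phi$ has a lifting factorization.
\end{theorem}
\begin{proof}
By a theorem of Lagarias and Wang \cite{LW}, we can choose $g_1$ such that the compact set $Q$ with $AQ=Q\cup(Q+g_1)$ tiles the plane by $\Z^2$. Thus $1_Q$ has orthonormal translates and is refinable with polyphase row $(1,1)$. For real $\lambda$ we put
$$
P_\lambda=M_\lambda\begin{pmatrix}1&1\\1&-1\end{pmatrix},\qquad\tilde P_\lambda=2(P_\lambda^*)^{-1}.
$$
Their first rows define real masks, supported in a fixed finite set, and operators $S_\lambda$ and $\tilde S_\lambda$. These depend continuously on $\lambda$ in the operator norm, and $\tilde S_0=S_0$. We will show that the cascade algorithm converges for small $\lambda$, by a standard perturbation argument, compare \cite{HJ}.

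Choose a compact set $\Omega\supset Q$ such that all these operators preserve $L^2(\Omega)$, and let $Z$ be the space of $f\in L^2(\Omega)$ with $\sum_gf(\cdot-g)=0$. Both rows have the value $(1,1)$ at $z=(1,1)$. Hence the operators preserve $Z$, and $S_\lambda1_Q-1_Q$ and $\tilde S_\lambda1_Q-1_Q$ lie in $Z$.

Write $A^jQ=Q+\Delta_j$ with $\Delta_j\subset\Z^2$, so that $S_0^jf(x)=\sum_{g\in\Delta_j}f(A^jx-g)$. Put $W=\Z^2\cap(Q-\Omega)$. If $f\in Z$, then this sum vanishes for $A^jx\in Q+g$ unless $g+W$ meets both $\Delta_j$ and its complement. If $n_j$ is the number of such $g$, we get $\|S_0^jf\|^2\leq2^{-j}n_j|W|\,\|f\|^2$. For each $g\in\Z^2$, the number $2^{-j}|\Delta_j\triangle(\Delta_j+g)|$ is the measure of $Q\triangle(Q+A^{-j}g)$, which tends to zero. So $2^{-j}n_j\to0$, and some power of $S_0$ is a strict contraction on $Z$. The same then holds for $S_\lambda$ and $\tilde S_\lambda$ when $\lambda$ is small.

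Fix such a $\lambda$ with $0<\lambda<1$. The sequences $S_\lambda^j1_Q$ and $\tilde S_\lambda^j1_Q$ converge in $L^2(\Omega)$ to real refinable functions $\phi$ and $\tilde\phi$ with integral $1$. Since $P_\lambda\tilde P_\lambda^*=2I$, bi-orthogonality of the translates is preserved in each step, so it holds in the limit. Finally, suppose that $P\in GE_2(\A)$ has the same first row as $P_\lambda$. Then $P_\lambda P^{-1}$ is triangular, so $M_\lambda\in GE_2(\A)$. This contradicts Theorem \ref{main}.
\end{proof}

\end{document}
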